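\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\hS}{\widehat S}
\newcommand{\htau}{\widehat\tau}
\newcommand{\V}{\mathcal V}
\newcommand{\U}{\mathcal U}
\newcommand{\CC}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\Cov}{\mathsf{Cov}}
\newcommand{\Up}{\mathsf{Up}}
\newcommand{\err}{\mathsf e}
\newcommand{\harm}{\mathrm{hm}}
\newcommand{\hharm}{\widehat{\mathrm{hm}}}
\DeclareMathOperator{\capa}{cap}

\title{Conditioned walks and the end of covering:\\
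the last unvisited clusters of the two-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe how simple random walk finishes covering the two-dimensional discrete torus. The last unvisited sites form distant clusters of bounded size, whose shapes are asymptotically independent and identically distributed. Their law is obtained from the vacant set of two-dimensional random interlacements as the level decreases to its critical value, and each cluster is erased by the time reversal of a walk conditioned to avoid the origin. In particular, the probability that the last two sites to be covered are adjacent converges to a number in $(0,1)$. This answers a question of Dembo, Peres, Rosen and Zeitouni.

\medskip\noindent
\textbf{Keywords:} simple random walk; conditioning; cover time; late points; random interlacements.

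\noindent\textbf{MSC:} 60J10; 60G50; 60G70; 82C41.
\end{abstract}

\section{Introduction and main results}

The two-dimensional simple random walk (SRW) conditioned to avoid the origin, written $\hS$, entered the theory of cover times through the work of Comets, Popov and Vachkovskaia \cite{CPV}. They built from it the two-dimensional random interlacements $\mathrm{RI}(\alpha)$, a Poisson cloud of $\hS$-trajectories. Its vacant set $\V^\alpha$ is the limit of the unvisited set around a fixed site of the torus $\Z_N^2$, when that site is conditioned to be unvisited at time $\frac{4\alpha}{\pi}N^2\ln^2N$. The cover time corresponds to $\alpha=1$, by \cite{DPRZ04}. A good deal is now known about these objects:
\begin{itemize}
\item $\hS$ is transient, but visits every infinite set \cite{GPV};
\item two independent copies of $\hS$ meet infinitely often, and the future minimum of $|\hS|$ is very irregular, as shown by Popov, Rolla and Ungaretti \cite{PRU}; see also \cite{CPrate};
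\item $\V^\alpha$ is finite for $\alpha>1$ and infinite for $\alpha<1$ \cite{CPV}, and $\V^1$ is infinite \cite{CP17,CP01}.
\end{itemize}

By the last item, $\mathrm{RI}(1)$ cannot describe the surroundings of the site that is actually visited last. The geometry of the very end of covering is an old question. Brummelhuis and Hilhorst \cite{BH} predicted that late points cluster. Dembo, Peres, Rosen and Zeitouni \cite{DPRZ06} proved this, at the level of exponents, for $\alpha<1$. They asked for the distribution of the distance between the last two sites to be covered, and in particular whether the probability that these sites are adjacent tends to zero. In dimensions $d\geq3$ it does \cite{Bel}.

The cover \emph{time} is by now well understood. Its second-order term was found by Belius and Kistler \cite{BK} for Brownian motion and by Abe \cite{Abe} for SRW. Limit laws were recently obtained by Louidor and Saglietti \cite{LS1,LS2} for wired domains, by Zhou \cite{Zhou} for $\Z_N^2$, and by Dembo, Rosen and Zeitouni \cite{DRZ} for Brownian motion. The proofs in \cite{LS1,LS2,Zhou} count small, well-separated groups of unvisited sites at an earlier time, when there are about $\sqrt{\ln N}$ of them. To our knowledge, the limit law of what is inside such a group has not been identified. Our aim is to find it, and to show that it is given by the conditioned walk and random interlacements.

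We need some notation. Let $S$ be SRW on $\Z^2$ and let $a$ be its potential kernel, so that $a(0)=0$ and
\[
a(x)=a(|x|)+O(|x|^{-2}),\qquad\text{where }\ a(r):=\tfrac2\pi\ln r+\tfrac{2\gamma+3\ln2}{\pi}.
\]
The walk $\hS$ jumps from $x\ne0$ to a neighbor $y$ with probability $a(y)/(4a(x))$. When started from $0$, it takes a uniform first step. We also write $\hS$ for its range. Entrance times are denoted by $\tau(\cdot)$ for SRW and by $\htau(\cdot)$ for $\hS$. We write $B(x,r)$ for the discrete Euclidean disk, $B(r)=B(0,r)$, and $\partial A$ for the internal boundary of $A$. If $A$ is finite, $\harm_A$ is its harmonic measure from infinity and $\capa(A)=\sum_y\harm_A(y)a(y-x)$, which does not depend on the choice of $x\in A$ \cite[Section 6.6]{LL}. For finite $A\ni0$ put
\[
q(A):=\PP_0[A\subseteq\hS]>0.
\]
The trajectories of $\mathrm{RI}(\alpha)$ carry independent uniform labels, which we use only to order them. We take the following facts from \cite{CPV}; see also \cite[Proposition 1.1]{PRU}.

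\begin{proposition}\label{p:known}
\begin{itemize}
\item[(i)] The walk $\hS$ is transient, and $1/a(\hS)$ is a martingale until $\hS$ reaches a neighbor of the origin.
\item[(ii)] For $x,y\neq0$ we have $\PP_y[\htau(x)<\infty]=\dfrac{a(x)+a(y)-a(x-y)}{2a(y)}$.
\item[(iii)] Let $A\supsetneq\{0\}$ be finite. The trajectories of $\mathrm{RI}(\alpha)$ that hit $A$, observed from their first entrance, are a $\mathrm{Poisson}(\pi\alpha\capa(A))$ number of independent $\hS$-walks with initial law $\hharm_A:=a\cdot\harm_A/\capa(A)$. In particular, $\PP[A\subseteq\V^\alpha]=e^{-\pi\alpha\capa(A)}$.
\end{itemize}
\end{proposition}

A \emph{shape} is a nonempty finite subset of $\Z^2$ considered up to translation. Our first result constructs the law of the clusters.

\begin{theorem}\label{t:RI}
There are a constant $\kappa\in(0,\infty)$ and a probability measure $\nu$ on shapes such that, for every finite $A\ni0$,
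\begin{align}
\PP[\V^\alpha=A]&=\bigl(\kappa\,\nu(A)+o(1)\bigr)(\alpha-1)&&\text{as }\alpha\downarrow1,\label{e:RI1}\\
\PP[\V^1\cap B(R)=A]&=\frac{\kappa\,\nu(A)+o(1)}{\sqrt{2\pi\ln R}}&&\text{as }R\to\infty,\label{e:RI2}
\end{align}
and $\EE[1/\#\V^\alpha]\sim\kappa(\alpha-1)$ as $\alpha\downarrow1$. We have $\nu(A)>0$ if and only if $\Z^2\setminus A$ is connected. The mean of $\#A$ under $\nu$ is infinite.
\end{theorem}

Now let $X$ be discrete-time SRW on $\Z_N^2$, started from the uniform distribution, and let $\U(t)=\{x:\tau(x)>t\}$. Differences of sites are identified with points of $(-N/2,N/2]^2$. Put
\[
h:=\tfrac2\pi N^2\ln N,\qquad t(s):=h\,(2\ln N-\ln\ln N+s).
\]
Call $x$ \emph{locally last} if it is the last site of $B(x,\sqrt N)$ to be visited. List these sites as $x_1,x_2,\dots$ so that the times $T_i=\tau(x_i)$ decrease. Thus $T_1$ is the cover time. Define the $i$th cluster, and the past of the walk as seen from a site $x$, by
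\[
\CC_i:=\{y-x_i:\ T_{i+1}<\tau(y)\leq T_i\},\qquad
w^x:=\bigl(X_{\tau(x)-t}-x\bigr)_{0\leq t\leq\tau(x)}.
\]
The following is the main result of the paper.

\begin{theorem}\label{t:torus}
Fix $k\geq1$ and let $N\to\infty$. With probability tending to one there are more than $k$ locally last sites, and the following statements hold.
\begin{itemize}
\item[(i)] The pairs $(\CC_i,w^{x_i})$, $i\leq k$, converge in law to independent copies of the pair $(\CC,w)$ given by
\begin{equation}\label{e:law}
\PP[\CC=A,\ w\in\cdot\,]=\nu(A)\,\PP_0[A\subseteq\hS,\ \hS\in\cdot\,],\qquad A\ni0\text{ finite}.
\end{equation}
They are asymptotically independent of $\bigl(x_i/N,\,(T_i-t(0))/h\bigr)_{i\leq k}$.
\item[(ii)] The number of steps between the first visit to $x_i+\CC_i$ and $T_i$ is tight. For $i\ne j$ we have $\ln|x_i-x_j|/\ln N\to1$ in probability.
\item[(iii)] The gaps $(T_i-T_{i+1})/h$, $i\leq k$, converge to independent exponential variables with rates $i$, and are asymptotically independent of $T_{k+1}$.
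\end{itemize}
\end{theorem}

Convergence of paths means convergence of any fixed number of initial steps. Asymptotic independence means that the covariances of bounded uniformly continuous test functions tend to zero.

\begin{corollary}\label{c:two}
Let $y_N$ be the second last site to be covered. For every $z\neq0$,
\[
\PP[y_N-x_1=z]\to p(z):=\PP\bigl[z\text{ is the first site of }\CC\setminus\{0\}\text{ that $w$ leaves forever}\bigr]>0,
\]
and $\sum_zp(z)=1-\nu(\{0\})<1$. Moreover, $\ln|y_N-x_1|/\ln N$ converges in law to a Bernoulli variable with parameter $\nu(\{0\})$. In particular, the probability that the last two sites are adjacent has a limit in $(0,1)$.
\end{corollary}

The only fact about cover times used in these results is Abe's theorem \cite{Abe}: for some $c\in(0,1)$,
\begin{equation}\label{e:Abe}
\PP\bigl[|T_1-t(0)|\leq h(\ln\ln N)^c\bigr]\to1.
\end{equation}
The main theorem of the preprint \cite{Zhou} states that $\PP[T_1\leq t(s)]\to\EE\exp(-Ze^{-s})$ for all $s$. Here $Z\in(0,\infty)$ is a constant multiple of the total mass of the critical Gaussian multiplicative chaos of the zero-average free field on the unit torus. We use that theorem only for the next corollary.

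\begin{corollary}\label{c:cox}
The sequence $\bigl((T_i-t(0))/h,\ \text{shape of }\CC_i\bigr)_{i\geq1}$ converges, in finite-dimensional distributions, to the ordered atoms of a Cox process with intensity $Ze^{-s}ds\otimes\nu$. For $s\in\mathbb R$ and $v\in[0,1]$, the number of unvisited sites satisfies
\[
\EE\,v^{\#\U(t(s))}\to\EE\exp\Bigl(-Ze^{-s}\sum_{\text{\rm shapes }A}\nu(A)\bigl(1-v^{\#A}\bigr)\Bigr).
\]
\end{corollary}

\begin{remark}
Theorem \ref{t:torus} is a counterpart for covering of the cluster law of the Gaussian free field found by Biskup and Louidor \cite{BL}. We do not identify the limit law of the macroscopic positions $x_i/N$. In view of \cite{LS2}, they should be independent samples from the normalized critical chaos.
\end{remark}

The proofs also give the whole picture around the last site. Let $\PP^\alpha$ be the law of an $\hS$-walk from $0$, followed by the trajectories of an independent $\mathrm{RI}(\alpha)$. The \emph{print} of a list of paths in $B(r)$ is the sequence of its successive positions in $B(r)$.

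\begin{proposition}\label{p:local}
For each $r$, the following three laws converge in total variation to the same limit: the print in $B(r)$ of $w^{x_1}$ as $N\to\infty$, the print under $\PP^\alpha[\,\cdot\mid\Z^2\text{ is covered}]$ as $\alpha\downarrow1$, and the print under $\PP^1[\,\cdot\mid B(R)\text{ is covered}]$ as $R\to\infty$.
\end{proposition}

The method is to count excursions across concentric annuli, as in \cite{DPRZ04,DPRZ06}. Suitably normalized, the count is a local value of the level $\alpha$. As we move inwards it evolves like a squared Bessel process of dimension two; related Bessel descriptions are central in \cite{BK,BRZ}. Covering a disk then amounts to keeping this process above $1$. As in \cite{BL}, entropic repulsion makes the precise position of the barrier irrelevant except at bounded scales, and $\kappa\nu$ appears as a boundary derivative of a solution of the heat equation. No second moment estimate is needed to locate the barrier. We use instead that two sites which are last in their own disks of radius $r$ are more than $r$ apart (Lemma \ref{l:below}).

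Section \ref{s:aux} collects hitting estimates. Section \ref{s:exc} compares excursions on different scales, and Section \ref{s:cover} gives the asymptotics of the probability of covering a disk. Theorem \ref{t:RI} is proved in Section \ref{s:RI}. Theorem \ref{t:torus}, its corollaries and Proposition \ref{p:local} are proved in Section \ref{s:torus}.

\medskip\noindent\textbf{Notational remarks.}
The letters $c,C$ stand for positive constants whose values may vary. We write $f\asymp g$ if $cg\leq f\leq Cg$, and $f\sim g$ if $f/g\to1$. Indices of scales are always assumed to be large enough. A quantity indexed by $j$ is \emph{negligible} if it is $O(e^{-j^c})$. We write $\Gamma_k$ for a sum of $k$ independent standard exponential variables, independent of everything else. Throughout, $n:=\ln N$.

\section{Auxiliary results}\label{s:aux}

We work on the scales $r_j:=(j!)^{10}$ and write $B_j=B(r_j)$ and $\partial_j=\partial B_j$. Put
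\[
\rho_j:=\tfrac\pi2a(r_j),\quad g_j:=\rho_{j+1}-\rho_j,\quad
\Delta_j:=\frac12\Bigl(\frac1{\rho_j}-\frac1{\rho_{j+1}}\Bigr),\quad
u_j:=\frac1{4\rho_{j+1}},\quad b_j:=u_j^{9/10}.
\]
Then $\rho_j=\ln r_j+O(1)\sim10j\ln j$ and $g_j=10\ln(j+1)$. Also,
\begin{equation}\label{e:scales}
\Delta_j=\frac{g_j}{2\rho_j\rho_{j+1}}\asymp\frac1{j^2\ln j},\qquad
b_j\rho_j\asymp\rho_j^{1/10},\qquad \frac{b_j^2}{\Delta_j}\geq cj^{1/10}.
\end{equation}
On $\partial_j$ we have $\frac\pi2a=\rho_j+O(1/r_j)$.

\begin{lemma}\label{l:hit}
Let $p_j:=\Delta_{j+1}/(\Delta_j+\Delta_{j+1})$, which tends to $1/2$.
\begin{itemize}
\item[(i)] For $i<j<l\leq\infty$ and $y\in\partial_j$,
\[
\PP_y[\htau(\partial_i)<\htau(\partial_l)]=\bigl(1+O(r_i^{-1})\bigr)\frac{\rho_j^{-1}-\rho_l^{-1}}{\rho_i^{-1}-\rho_l^{-1}}.
\]
\item[(ii)] For $x\in\partial_j$, $y\in\partial_{j+1}$ and $z\in\partial_{j+2}$,
\begin{align*}
\PP_y[\hS_{\htau(\partial_j\cup\partial_{j+2})}=x]&=(1+O(j^{-9}))\,p_j\,\hharm_{B_j}(x),\\
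\PP_y[\hS_{\htau(\partial_{j+2})}=z]&=(1+O(j^{-9}))\,\PP_0[S_{\tau(\partial_{j+2})}=z].
\end{align*}
\item[(iii)] Let $x\in B_j\setminus\{0\}$ and $s=\frac\pi2a(x)$. An $\hS$-walk with initial law $\hharm_{B_j}$ visits $x$ before $\partial_{j+1}$ with probability $2s\Delta_j/(2-s/\rho_{j+1})+O(j^{-10})$.
\end{itemize}
\end{lemma}

\begin{proof}
Item (i) is optional stopping for $1/a(\hS)$.

For (ii), recall that the $\hS$-probability of a path from $y$ to $x$ avoiding $0$ is $a(x)/a(y)$ times its SRW probability. By \cite[Theorem 2.1.3]{Law}, the entrance law of SRW in $B_j$ from any point of $\partial_{j+1}\cup\partial_{j+2}$ is $(1+O(j^{-9}))\harm_{B_j}$. Subtracting the paths that reach $\partial_{j+2}$ first, and using the martingale $a(S)$, we get
\[
\PP_y[S_{\tau(\partial_j\cup\partial_{j+2})}=x]=\harm_{B_j}(x)\Bigl(\frac{g_{j+1}}{g_j+g_{j+1}}+O(j^{-9})\Bigr).
\]
This gives the first formula, because $p_j=\frac{\rho_j}{\rho_{j+1}}\frac{g_{j+1}}{g_j+g_{j+1}}$. Next let $f(y)=\PP_y[S_{\tau(\partial_{j+2})}=z]$. The Harnack inequality and the difference estimates \cite[Section 1.7]{Law} give $f(y)=(1+O(j^{-10}))f(0)$. The second probability in (ii) equals
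\[
\frac{a(z)}{a(y)}\bigl(f(y)-\PP_y[\tau(0)<\tau(\partial_{j+2})]f(0)\bigr),
\]
and $\PP_y[\tau(0)>\tau(\partial_{j+2})]=(1+O(r_j^{-1}))a(y)/a(z)\geq1/2$. The second formula follows.

For (iii) we use Proposition \ref{p:known}(ii). From $\hharm_{B_j}$, the probability of ever visiting $x$ is $a(x)/(2\capa(B_j))=s/(2\rho_j)+O(r_j^{-1})$. From $\partial_{j+1}$ it is $s/(2\rho_{j+1})+O(j^{-10})$. So the required probability $p$ solves $s/(2\rho_j)=p+(1-p)s/(2\rho_{j+1})+O(j^{-10})$.
\end{proof}

\begin{lemma}\label{l:torus}
For SRW on $\Z_N^2$ the following statements hold.
\begin{itemize}
\item[(i)] $\EE_x\tau(0)=N^2a(x)+O(N|x|)$. In particular, $\bar h:=\max_x\EE_x\tau(0)=h+O(N^2)$.
\item[(ii)] For every set $A$ and integer $t\geq0$, we have $\sum_{x\in A}\PP_x[\tau(0)>t]\leq N\sqrt{\#A}\,e^{-t/\bar h}$.
\item[(iii)] Let $\Theta=\tau(B_j)$, where $\rho_j/n$ stays in a compact subset of $(0,1)$. Uniformly in $y\in\partial_{j+1}$,
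\[
\EE_y\Theta\sim hg_j/n,\qquad\max_z\EE_z\Theta\sim(1-\rho_j/n)h.
\]
Moreover, $\EE_x\Theta^k\leq k!\,\EE_x\Theta\,(\max_z\EE_z\Theta)^{k-1}$ for all $x$ and $k\geq1$.
\end{itemize}
\end{lemma}

\begin{proof}
The zero-average Green function of the torus has the standard asymptotics $\frac2\pi\ln\frac N{1+|x|}+O(1)$, so $N^{-2}\EE_x\tau(0)-a(x)+|x|^2/N^2$ is bounded. This function vanishes at $0$ and is harmonic in all of $B(N/3)$, since the mean return time to $0$ is $N^2$. The difference estimates give (i).

The transition matrix killed at $0$ is symmetric and nonnegative, and its Green matrix has row sums at most $\bar h$. Its norm is therefore at most $1-1/\bar h$, and (ii) follows from Cauchy--Schwarz.

The first two claims of (iii) follow from (i) and the identity $\EE_z\Theta=\EE_z\tau(0)-\EE_z\EE_{X_\Theta}\tau(0)$. The last one is Kac's moment inequality.
\end{proof}

\section{On the excursions of conditioned walks}\label{s:exc}

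A \emph{configuration} is an ordered list of nearest-neighbor paths, the first of which starts at $0$, with no other visit to $0$. Its $j$-\emph{excursions} are defined as follows. The one with index $0$ is the first path up to its first visit to $\partial_{j+1}$. Each further one runs from the next entrance in $B_j$ to the next visit to $\partial_{j+1}$. Let $M_j$ be the largest index, let $\omega_j$ be the list of the $M_j+1$ excursions, and let $\F_j=\sigma(\omega_j)$.

The list $\omega_{j+1}$ is itself a configuration and determines $\omega_j$. An event is \emph{local} if it belongs to some $\F_j$. An example is
\[
\Cov_j:=\{\text{every site of $B_j$ is visited}\}\in\F_j.
\]

Let $\QQ_j^\alpha$ be the following law of $\omega_j$. The number $M_j$ is $\mathrm{Poisson}(\alpha/\Delta_j)$, and the excursions are independent $\hS$-walks stopped on $\partial_{j+1}$. The one with index $0$ starts at $0$, and the others have initial law $\hharm_{B_j}$.

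Under $\QQ_j^\alpha$ and under $\PP^\alpha$, given the number of $j$-excursions and their endpoints, they are independent $\hS$-walks conditioned on their final points. We call such walks \emph{bridges}. On the torus we have
\begin{equation}\label{e:weight}
\PP[w^x=\gamma]=N^{-2}4^{-|\gamma|}
\end{equation}
for every path $\gamma$ that starts at $0$ and does not return there. So the $j$-excursions of $w^x$ are also independent bridges, given their number, their endpoints and all the remaining pieces of $w^x$, provided $w^x$ ends outside $B_{j+1}$.

\begin{lemma}[Change of scale]\label{l:step}
Suppose that $\omega_{j+1}$ consists of $M+1$ independent bridges with arbitrary given endpoints. Then the law of $\omega_j$ is within total variation distance $Cj^{-9}(M+1)$ of the mixture $\EE\,\QQ_j^{\Delta_{j+1}\Gamma_{M+1}}$.
\end{lemma}

\begin{proof}
Consider a bridge from $y\in\partial_{j+1}$ to $z\in\partial_{j+2}$, and let $f=\PP_0[S_{\tau(\partial_{j+2})}=z]$. From any point of $\partial_{j+1}$, the walk $\hS$ first reaches $\partial_{j+2}$ at $z$, without visiting $B_j$, with probability $(1-p_j+O(j^{-9}))f$. This follows from Lemma \ref{l:hit}(ii) by subtracting the paths that make a $j$-excursion.

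By the strong Markov property and the same lemma, the probability that the $j$-excursions of the bridge are $\gamma_1,\dots,\gamma_k$ is therefore
\[
(1+O(j^{-9}))^{k+1}\,p_j^k(1-p_j)\prod_{i=1}^k\PP_{\hharm_{B_j}}[\hS\text{ begins with }\gamma_i].
\]
So, up to a total variation error $O(j^{-9})$, the bridge contains a geometric number of independent excursions with the law used in $\QQ_j^\alpha$. The bridge from $0$ is treated in the same way, with an extra factor for its initial excursion. The geometric variable has mean $\Delta_{j+1}/\Delta_j$, so it is $\mathrm{Poisson}(\Delta_{j+1}\Gamma_1/\Delta_j)$. It remains to add the contributions of the $M+1$ bridges.
\end{proof}

Let $\Lambda(t)$ be the squared norm of a standard planar Brownian motion, and put $\Lambda_j=\Lambda(u_j)$. Note that time runs forward as $j$ decreases. We write $\mathsf P_jf(\alpha)=\EE[f(\Lambda_j)\mid\Lambda_{j+1}=\alpha]$. Since $u_j-u_{j+1}=\Delta_{j+1}/2$, the Poisson representation of the noncentral $\chi^2$ law says that
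\begin{equation}\label{e:chi}
\text{given }\Lambda_{j+1}=\alpha,\qquad\Lambda_j\overset{\text{law}}=\Delta_{j+1}\Gamma_{1+\mathrm{Poisson}(\alpha/\Delta_{j+1})}.
\end{equation}

\begin{corollary}\label{c:step}
Let $F\in\F_j$ and $f(\alpha)=\QQ_j^\alpha[F]$. For $m\geq j$,
\begin{align}
\bigl|\QQ_{j+1}^\alpha[F]-\mathsf P_jf(\alpha)\bigr|&\leq Cj^{-6}(1+\alpha),\label{e:one}\\
\bigl|\QQ_m^\alpha[F]-\EE[f(\Lambda_j)\mid\Lambda_m=\alpha]\bigr|&\leq Cj^{-5}(1+\alpha),\label{e:many}\\
\bigl|\PP^\alpha[F]-\EE[f(\Lambda_j)\mid\Lambda(0)=\alpha]\bigr|&\leq Cj^{-5}(1+\alpha).\label{e:RIQ}
\end{align}
\end{corollary}

\begin{proof}
Lemma \ref{l:step} and \eqref{e:chi} give \eqref{e:one}, and iteration gives \eqref{e:many}.

Under $\PP^\alpha$, the number of interlacement trajectories that hit $B_m$ is Poisson with mean $(2+o(1))\alpha\rho_m$. By Lemma \ref{l:hit}(i), after each $m$-excursion a trajectory escapes with conditional probability $(2+o(1))\Delta_m\rho_m$. Hence $\Delta_mM_m\to\alpha$ in $L^2$, and the same holds for $\Delta_m\Gamma_{M_m+1}$. Apply Lemma \ref{l:step} on scale $m$, then \eqref{e:many}, and let $m\to\infty$. Since $f$ is continuous, we obtain \eqref{e:RIQ}.
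\end{proof}

We now show that covering succeeds above the level $1+b_j$ and fails below $1-b_j$. In the first statement we want to do without the beginning of the configuration. Call a $j$-excursion \emph{early} if its index is at most $I_j:=\lfloor b_j/(2\Delta_j)\rfloor$. Let $G_j\in\F_j$ be the event that
\begin{itemize}
\item the $j$-excursions that are not early cover $B_j\setminus B_{j-1}$, and
\item if $j$ is even, every $(j/2)$-excursion contained in an early $j$-excursion is early.
\end{itemize}

\begin{lemma}\label{l:above}
If $\alpha\geq1+b_j$, then $\QQ_j^\alpha[G_j^c]\leq Cj^{-6}$.
\end{lemma}

\begin{proof}
By \eqref{e:scales} and a Poisson tail bound, at least $(1+b_j/4)/\Delta_j$ excursions are not early, up to a negligible probability. By Lemma \ref{l:hit}(iii), each of them visits a given site of $B_j\setminus B_{j-1}$ with probability at least $\Delta_j(2\rho_j-C\ln j)$. The expected number of sites that they miss is then at most
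\[
Ce^{2\rho_j}\exp\bigl(-(1+b_j/4)(2\rho_j-C\ln j)\bigr),
\]
which is negligible.

Now let $j=2i$ and $D=\frac12(\rho_i^{-1}-\rho_{j+1}^{-1})\asymp\rho_i^{-1}$. By Lemma \ref{l:hit}(i), a $j$-excursion of positive index reaches $B_i$ with probability $(1+o(1))\Delta_j/D$. Each of its $i$-excursions is its last with conditional probability $(1+o(1))\Delta_i/D$. So the number $\xi$ of its $i$-excursions satisfies
\[
\EE\exp\Bigl(\frac{\Delta_i\xi}{10D}\Bigr)\leq\exp\Bigl(\bigl(\tfrac19+o(1)\bigr)\frac{\Delta_j}D\Bigr).
\]
For the $j$-excursion of index $0$ this expectation is bounded. Since $b_j/b_i\to2^{-9/10}<3/5$, the second requirement of $G_j$ fails with probability at most
\[
C\exp\Bigl(\frac{b_j/9-b_i/10+o(b_i)}{2D}\Bigr)\leq Ce^{-cb_i\rho_i}.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:below}
If $\alpha\leq1-b_j$, then $\QQ_j^\alpha[\Cov_j]\leq Cj^{-6}$.
\end{lemma}

\begin{proof}
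Take a torus with $N\geq10r_{j+2}$. The event $w^x\in\Cov_j$ says that $x$ is the last site of $B(x,r_j)$ to be visited. Two such sites are more than $r_j$ apart, so there are at most $CN^2r_j^{-2}$ of them. By translation invariance,
\begin{equation}\label{e:pack}
\PP[w^0\in\Cov_j]\leq Ce^{-2\rho_j}.
\end{equation}
Let $M=\lfloor(1-b_j/2)/\Delta_{j+1}\rfloor$, and let $E$ be the event that $w^0$ ends outside $B_{j+2}$ and has $M_{j+1}=M$. In forward time, $E$ says that $X$ starts outside $B_{j+2}$, that its first $M$ excursions from $B_{j+1}$ to $\partial_{j+2}$ miss $0$, and that the next one hits $0$. Each such excursion misses $0$ with conditional probability $\rho_{j+1}/\rho_{j+2}+O(r_j^{-1})$. Hence
\[
\PP[E]\geq\frac cj\exp\Bigl(-\frac{Mg_{j+1}}{\rho_{j+1}}\Bigr)\geq\frac cj\exp\bigl(-(2-b_j)\rho_{j+2}\bigr).
\]
Comparing with \eqref{e:pack}, we see that $\PP[w^0\in\Cov_j\mid E]$ is negligible. By Lemma \ref{l:step},
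\[
\EE\,\QQ_j^{\Delta_{j+1}\Gamma_{M+1}}[\Cov_j]\leq Cj^{-6}.
\]
Finally, $\QQ_j^\alpha[\Cov_j]$ increases with $\alpha$, and $\Delta_{j+1}\Gamma_{M+1}\geq1-b_j$ with probability at least $1/2$.
\end{proof}

An initial segment of the first path, possibly the whole of it, is called $j$-\emph{early} if all the $j$-excursions that start during it are early. On $G_{2j}$, a $2j$-early segment is $j$-early. By downward induction we get the following statement.

\begin{lemma}\label{l:early}
Suppose that $G_j$ holds for $K<j\leq m$, and that an initial segment is $j$-early for $m/2<j\leq m$. Then it is $j$-early for $K<j\leq m$, and every site of $B_m\setminus B_K$ is visited after it.
\end{lemma}

\section{The probability of covering a disk}\label{s:cover}

We begin with an upper bound of the right order.

\begin{lemma}\label{l:upper}
We have $\QQ_j^\alpha[\Cov_j]\leq C\bigl((\alpha-1)_++b_j\bigr)$.
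\end{lemma}

\begin{proof}
Let $\psi(y)=y-y^{3/2}$ on $[0,4/9]$, extended by constants to a continuous nondecreasing function on $\mathbb R$. Let $C_0$ be the constant of Lemma \ref{l:below}. We prove by induction that
\[
\QQ_j^\alpha[\Cov_j]\leq A_j\,\psi(\alpha-1+2b_j)+C_0j^{-6}\qquad\text{for all }\alpha,
\]
with a bounded increasing sequence $A_j$. For a large $j_0$ this holds with $A_{j_0}=1/\psi(b_{j_0})$.

To pass from $j$ to $j+1$, put $y=\alpha-1+2b_{j+1}$. If $y\leq b_{j+1}$ we use Lemma \ref{l:below}, and if $y\geq1/3$ the bound is trivial. Otherwise, given $\Lambda_{j+1}=\alpha$, let $\xi=\Lambda_j-\alpha+2(b_j-b_{j+1})$. Then $0\leq\EE\xi\leq C\Delta_ju_j^{-1/10}$ and $\EE\xi^2\geq c\Delta_j$. The event $|\xi|>y/4$ has negligible probability. Taylor's formula gives
\[
\EE\psi(y+\xi)\leq\psi(y)+\Delta_j\bigl(Cu_j^{-1/10}-cy^{-1/2}\bigr)+Cj^{-6}.
\]
The bracket is positive only if $y\geq cu_j^{1/5}$, and then it is at most $Cu_j^{-3/10}\psi(y)$. Also, $j^{-6}\leq Cj^{-4}\psi(y)$. Since $\Cov_{j+1}\subseteq\Cov_j$, \eqref{e:one} shows that we may take $A_{j+1}=(1+Cj^{-3/2})A_j$.
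\end{proof}

Let $\zeta$ be the time at which $\Lambda$ hits $1$. If $\Lambda(0)=\alpha>1$ and $0<t\leq1$, then
\begin{equation}\label{e:bessel}
\PP[\zeta>t]\leq C\frac{\alpha-1}{\sqrt t},\qquad
\alpha-1\leq\EE[\Lambda(t)-1;\ \zeta>t]\leq C(\alpha-1).
\end{equation}
Indeed, before $\zeta$ the process $\sqrt\Lambda$ is a Brownian motion with drift in $[0,1/2]$, which gives the first bound. The expectation equals $\alpha-1+2\EE[\zeta\wedge t]$, because $\Lambda(t)-2t$ is a martingale. By \eqref{e:scales} we also have that
\begin{equation}\label{e:nohit}
\PP[\zeta\leq u_j-u_{j+1}]\ \text{ is negligible, uniformly in }\alpha>1+b_{j+1}.
\end{equation}

Call a family $(f_j)_{j\geq K}$ of functions from $[0,\infty)$ to $[0,1]$ \emph{admissible} if, with a universal constant $C$,
\begin{align}
|f_{j+1}(\alpha)-\mathsf P_jf_j(\alpha)|&\leq Cj^{-6}(1+\alpha)&&\text{for }\alpha>1+b_{j+1},\label{e:adm1}\\
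f_j(\alpha)&\leq Cb_j&&\text{for }\alpha\leq1+b_j.\label{e:adm2}
\end{align}
We abbreviate $\err=\err(m,K,\alpha):=b_m+(\alpha-1)_+u_K^{2/5}$.

\begin{lemma}[Comparison]\label{l:comp}
If two admissible families satisfy $f_K=\tilde f_K$ on $(1+b_K,\infty)$, then $|f_m(\alpha)-\tilde f_m(\alpha)|\leq C\err$ for all $m\geq K$ and $\alpha\geq0$.
\end{lemma}

\begin{proof}
We may assume that $\alpha>1+b_m$. Start from $\Lambda_m=\alpha$, and let $\Up_j=\{\Lambda_i>1+b_i\text{ for }j\leq i\leq m\}$. We claim that
\begin{equation}\label{e:up}
\EE[1+\Lambda_j;\ \Up_j]\leq C(\alpha-1)u_j^{-1/2}\qquad\text{for }j\leq m/2.
\end{equation}
For $i\geq j$ and $\alpha'>1$ let $\varphi_i(\alpha')=\EE[1+\Lambda(t);\ \zeta>t\mid\Lambda(0)=\alpha']$ with $t=u_j-u_i$. Put $\varphi_i=0$ on $[0,1]$. On $(1+b_{i+1},\infty)$, the difference $\mathsf P_i\varphi_i-\varphi_{i+1}$ is negligible by \eqref{e:nohit}, while $\varphi_{i+1}\geq b_{i+1}$ by \eqref{e:bessel}. So $\mathsf P_i\varphi_i\leq(1+Ci^{-2})\varphi_{i+1}$ there. By iteration the left side of \eqref{e:up} is at most $C\varphi_m(\alpha)$, and \eqref{e:bessel} proves the claim.

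Let $\sigma$ be the largest $j\in[K,m]$ with $\Lambda_j\leq1+b_j$, and let $\sigma=K$ if there is none. By \eqref{e:adm1} alone,
\begin{equation}\label{e:stop}
|f_m(\alpha)-\EE f_\sigma(\Lambda_\sigma)|\leq C\sum_{j=K}^{m-1}j^{-6}\,\EE[1+\Lambda_{j+1};\ \Up_{j+1}]\leq C\err.
\end{equation}
Here we used \eqref{e:up} when $j+1\leq m/2$, and $\EE\Lambda_{j+1}\leq1+\alpha$ otherwise. The same holds for $\tilde f$.

The difference $|f_\sigma-\tilde f_\sigma|(\Lambda_\sigma)$ vanishes on $\Up_K$ and is at most $Cb_\sigma$ elsewhere. The event $\sigma>m/4$ contributes at most $Cb_m$ to its mean. For $i=2^kK\leq m/4$, the event $i\leq\sigma<2i$ implies $\Up_{2i}$, so it contributes at most $Cb_i(\alpha-1)u_i^{-1/2}=C(\alpha-1)u_i^{2/5}$. Summing over $k$ finishes the proof.
\end{proof}

Here is the family with which we compare. Suppose that $0\leq\chi(\alpha)\leq1\wedge C((\alpha-1)_++b_K)$. For $j\geq K$ put
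\begin{equation}\label{e:killed}
\chi_j(\alpha):=\mathbf 1_{\alpha>1}\,\EE\bigl[\chi(\Lambda(t));\ \zeta>t\bigm|\Lambda(0)=\alpha\bigr],\qquad t=u_K-u_j.
\end{equation}
This family satisfies \eqref{e:adm1} by \eqref{e:nohit}. For $\alpha\leq1+b_j$, \eqref{e:bessel} gives $\chi_j(\alpha)\leq Cb_j+Cb_K(1\wedge b_jt^{-1/2})$. Considering $u_j\geq u_K/2$ and $u_j<u_K/2$ separately, we obtain \eqref{e:adm2}. So $(\chi_j)$ is admissible.

\begin{proposition}\label{p:main}
For every local event $F$ there is $\kappa(F)\in[0,\infty)$ with the following property. For each $\varepsilon>0$ there are $\eta>0$ and $m_0$ such that
\[
\bigl|\QQ_m^\alpha[F\cap\Cov_m]-\kappa(F)(\alpha-1)_+\bigr|\leq\varepsilon(\alpha-1)_++Cb_m\qquad\text{for }m\geq m_0,\ \alpha\leq1+\eta.
\]
\end{proposition}

\begin{proof}
Take any large $K$ with $F\in\F_K$, and let $f_j(\alpha)=\QQ_j^\alpha[F\cap\Cov_j]$ for $j\geq K$. The events $\Cov_j$ and $\Cov_{j+1}$ coincide on $G_{j+1}$. So \eqref{e:one} and Lemmas \ref{l:above} and \ref{l:upper} show that $(f_j)$ is admissible. Taking $\chi=f_K$ in \eqref{e:killed}, we get from Lemma \ref{l:comp} that
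\begin{equation}\label{e:approx}
|f_m(\alpha)-\chi_m(\alpha)|\leq C\bigl(b_m+(\alpha-1)_+u_K^{2/5}\bigr).
\end{equation}
The expectation in \eqref{e:killed} is the Dirichlet heat semigroup of the exterior of the unit disk, applied to a bounded radial function. For $t>0$ it is smooth up to the unit circle, jointly in time and space, and it vanishes on the circle. Hence $\chi_m(\alpha)/(\alpha-1)$ has a finite limit $\kappa_K$ as $m\to\infty$ and $\alpha\downarrow1$ jointly.

Letting $m\to\infty$ and then $\alpha\downarrow1$ in \eqref{e:approx}, we find $|\kappa_K-\kappa_{K'}|\leq Cu_K^{2/5}$ for $K'\geq K$. Put $\kappa(F)=\lim_K\kappa_K$, and apply \eqref{e:approx} with $K$ large in terms of $\varepsilon$.
\end{proof}

We write $\kappa$ for the value of $\kappa(F)$ on the sure event. The next lemma will give tightness of the clusters. For an integer $\theta$, let $\CC^\theta$ be the set of sites that the first path visits during $[0,\theta]$ and that the configuration never visits afterwards. The \emph{mark} $\mathfrak m^\theta$ consists of $\CC^\theta$ and the first $\theta$ steps. It takes finitely many values, and is $\F_j$-measurable once $r_j>\theta$.

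\begin{lemma}\label{l:tight}
Let $\varepsilon>0$. For all large $\theta$ and then all large $m$ there are events $H_m\in\F_m$ such that
\[
\QQ_m^\alpha[\Cov_m\setminus H_m]\leq\varepsilon(\alpha-1)_++Cb_m\qquad\text{for all }\alpha,
\]
and the following holds on $\Cov_m\cap H_m$. If an initial segment is $j$-early for $m/2<j\leq m$, then every site of $B_m\setminus\CC^\theta$ is visited after it.
\end{lemma}

\begin{proof}
Let $2K\leq l\leq m/2$. Let $F\in\F_l$ be the event that some early $l$-excursion of positive index visits $B_K$, or that the one of index $0$ has more than $\theta$ steps. Put $H_m=F^c\cap\bigcap_{K<j\leq m}G_j$.

Suppose that $\Cov_m\cap H_m$ holds, and that a site of $B_m$ is not visited after the segment. By Lemma \ref{l:early} it lies in $B_K$ and is visited only by early $l$-excursions. It is then visited only by the one of index $0$, so it belongs to $\CC^\theta$.

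The family $\QQ_j^\alpha[\Cov_j\setminus\bigcap_{K<i\leq j}G_i]$ is admissible for the same reasons as in the previous proof, and it vanishes for $j=K$. By comparison with the zero family, it is at most $C\err(m,K,\alpha)$ for $j=m$. Next, \eqref{e:approx} with $l$ in place of $K$, together with \eqref{e:bessel}, gives
\[
\QQ_m^\alpha[F\cap\Cov_m]\leq C(\alpha-1)_+u_l^{-1/2}\sup_{\alpha'}\QQ_l^{\alpha'}[F]+C\err(m,l,\alpha).
\]
By Lemma \ref{l:hit}(i), the supremum is at most $CI_l\Delta_l\rho_K+\PP_0[\htau(\partial_{l+1})>\theta]$. Since $u_l^{-1/2}I_l\Delta_l\leq u_l^{2/5}$, it suffices to choose $K$, then $l$, and then $\theta$ large.
\end{proof}

\section{Finite vacant sets near criticality}\label{s:RI}

In this section we prove Theorem \ref{t:RI}. Under $\PP^\alpha$, the event $\Cov_m$ is $\{\V^\alpha\cap B_m\subseteq\hS\}$. For every local $F$,
\begin{equation}\label{e:local}
\begin{aligned}
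\PP^\alpha[F,\ \V^\alpha\subseteq\hS]&=(\kappa(F)+o(1))(\alpha-1)&&\text{as }\alpha\downarrow1,\\
\PP^1[F,\ \V^1\cap B(R)\subseteq\hS]&=(\kappa(F)+o(1))(2\pi\ln R)^{-1/2}&&\text{as }R\to\infty.
\end{aligned}
\end{equation}
To see this, apply \eqref{e:RIQ} to $F\cap\Cov_m$ and use Proposition \ref{p:main}. For the first line, let $m\to\infty$, so that $\Lambda_m\to\alpha$. For the second line with $R=r_m$, note that $\Lambda(0)=1$ gives
\[
\EE(\Lambda_m-1)_+\sim2\sqrt{u_m/(2\pi)}\sim(2\pi\rho_m)^{-1/2},
\]
which is much larger than $b_m$. The values $\Lambda_m>1+\eta$ give a negligible contribution. General $R$ follows by monotonicity, because $\rho_{m+1}\sim\rho_m$.

We shall also use that the whole path $\hS$ is $j$-early for all $m/2<j\leq m$, up to a negligible probability. Indeed, by Lemma \ref{l:hit}(i) it fails to be $j$-early with probability at most $(1-\Delta_j\rho_j)^{I_j}$.

\medskip\noindent\textbf{Lower bound.}
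Fix a finite $A\ni0$. We show that there is $c_A>0$ such that, for all large $K$,
\begin{equation}\label{e:lower}
\liminf_{\alpha\downarrow1}\frac{\PP[A\subseteq\V^\alpha\subseteq B_K]}{\alpha-1}\geq c_Au_K^{-1/2}.
\end{equation}
Let $F$ be the event that no $K$-excursion of positive index visits $A$, and let $f_j(\alpha)=\QQ_j^\alpha[F\cap\bigcap_{K<i\leq j}G_i]$. This family satisfies \eqref{e:adm1}. By Lemma \ref{l:hit}(iii), $f_K\geq c_A$ on $[0,2]$, uniformly in $K$. Let $\chi(\alpha)=(\alpha-1)\mathbf 1\{1<\alpha\leq1+\sqrt{u_K}\}$. Then \eqref{e:stop} gives
\[
f_m(\alpha)\geq c_Au_K^{-1/2}\,\EE[\chi(\Lambda_K);\ \Up_K\mid\Lambda_m=\alpha]-C\err.
\]
As $m$ varies, the expectations on the right form an admissible family. By Lemma \ref{l:comp} they are at least $\chi_m(\alpha)-C\err$.

On $\{\zeta>t\}$, the law of $\sqrt\Lambda$ has density $(\Lambda(t)/\alpha)^{1/4}\exp\bigl(\frac18\int_0^t\Lambda(s)^{-1}ds\bigr)$ with respect to that of linear Brownian motion. This density is bounded below for $\alpha\leq2$. So the reflection principle gives $\chi_m(\alpha)\geq c(\alpha-1)$ for $m\geq2K$ and $0<\alpha-1\leq\sqrt{u_K}$. For these $\alpha$ and large $K$ we conclude, after decreasing $c_A$, that
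\[
f_m(\alpha)\geq c_Au_K^{-1/2}(\alpha-1)-C_Kb_m.
\]
Under $\PP^\alpha$, Lemma \ref{l:early} shows that the event defining $f_m$ implies $A\subseteq\V^\alpha\cap B_m\subseteq B_K$, up to a negligible probability. Now \eqref{e:lower} follows from \eqref{e:RIQ} as $m\to\infty$.

Suppose in addition that $\Z^2\setminus A$ is connected. Given $A\subseteq\V^\alpha$, the trajectories still form a Poisson process. They cover $B_K\setminus A$ with probability bounded below uniformly in $\alpha\geq1$, since a single trajectory can do so. Covering $B_K\setminus A$ and covering $\Z^2\setminus B_K$ are increasing events. So the Harris--FKG inequality \cite[Theorem 20.4]{LP} and \eqref{e:lower} give
\begin{equation}\label{e:pos}
\liminf_{\alpha\downarrow1}\frac{\PP[\V^\alpha=A]}{\alpha-1}>0.
\end{equation}
Taking $A=\{0\}$ shows that $\kappa>0$.

\medskip\noindent\textbf{Existence of the limits.}
We always have $\CC^\theta\subseteq\V^\alpha$. Apply Lemma \ref{l:tight} with the whole of $\hS$ as the initial segment, and argue as for \eqref{e:local}. For every $\varepsilon>0$ and all large $\theta$ we obtain
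\begin{equation}\label{e:VC}
\begin{aligned}
\limsup_{\alpha\downarrow1}\ \PP^\alpha[\V^\alpha\neq\CC^\theta\mid\V^\alpha\subseteq\hS]&\leq\varepsilon/\kappa,\\
\limsup_{R\to\infty}\ \PP^1[\V^1\cap B(R)\neq\CC^\theta\mid\V^1\cap B(R)\subseteq\hS]&\leq\varepsilon/\kappa.
\end{aligned}
\end{equation}
By \eqref{e:local}, under both conditional measures the mark $\mathfrak m^\theta$ converges to the law
\[
\nu^\theta(z):=\kappa(\{\mathfrak m^\theta=z\})/\kappa,
\]
which has finite support. So the conditional laws of $\V^\alpha$ and of $\V^1\cap B(R)$ converge to one and the same probability measure on finite sets $A\ni0$. We define $\nu(A)$ by writing this measure as $\nu(A)q(A)$.

By independence, $\PP^\alpha[\V^\alpha=A\subseteq\hS]=\PP[\V^\alpha=A]\,q(A)$, and similarly in the critical case. This proves \eqref{e:RI1} and \eqref{e:RI2}. It also shows that the conditional law of $(\V^\alpha,\hS)$ converges to \eqref{e:law}. By \eqref{e:VC},
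\begin{equation}\label{e:marks}
\text{the total variation distance between $\nu^\theta$ and the law of $(\CC,w[0,\theta])$ tends to $0$}
\end{equation}
as $\theta\to\infty$.

\medskip\noindent\textbf{The measure $\nu$ is a probability on shapes.}
Let $x\in A$. Capacity is translation invariant, so $\PP[D\subseteq\V^\alpha]=\PP[D-x\subseteq\V^\alpha]$ for all finite $D\supseteq A$. By inclusion--exclusion and a monotone limit, $\PP[\V^\alpha=A]=\PP[\V^\alpha=A-x]$. Thus $\nu(A)$ depends only on the shape of $A$. We claim that
\begin{equation}\label{e:q}
\sum_{x\in A}q(A-x)=1.
\end{equation}
Give each path $\gamma$ the weight $4^{-|\gamma|}$. Let $q_R(x)$ be the total weight of the paths from $x$, stopped on reaching $\partial B(R)$, that visit all of $A$ and do not return to $x$. By the definition of $\hS$, we have $a(R)q_R(x)\to q(A-x)$.

By reversal, $\sum_xq_R(x)$ is the weight of the paths that start on $\partial B(R)$, do not return there, and end at the moment when they have covered $A$. Cut these paths at their first visit to $0$. The first parts have total weight $(1+o(1))/a(R)$, by the case $A=\{0\}$ of the previous limit. By recurrence, the continuations of each first part have total weight $1-o(1)$, uniformly. This proves \eqref{e:q}.

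Since $\sum_{A\ni0}\nu(A)q(A)=1$, \eqref{e:q} shows that $\nu$ has total mass one on shapes. For $\alpha>1$ it also gives $\PP^\alpha[\V^\alpha\subseteq\hS]=\EE[1/\#\V^\alpha]$, which is asymptotic to $\kappa(\alpha-1)$.

If $\Z^2\setminus A$ is connected, then $\nu(A)>0$ by \eqref{e:pos}. Otherwise it has a finite component, which no trajectory avoiding $A$ can enter, and so $\nu(A)=0$. Finally, the mean size under $\nu$ is $\sum_{A\ni0}\nu(A)$. By \eqref{e:lower} this is at least $cu_K^{-1/2}$ for all large $K$, so it is infinite. Theorem \ref{t:RI} is proved. \qed

\section{The last clusters on the torus}\label{s:torus}

Fix $\beta\in(1/2,1)$; constants may now depend on it. Let $m$ and $m'$ be the largest indices with $r_m\leq N^\beta$ and $r_{m'}\leq N^{(1+\beta)/2}$. Then
\[
m\asymp n/\ln n,\qquad b_m\asymp n^{-9/10},\qquad u_{m+5}-u_{m'}\asymp1/n.
\]
Put $t_\pm=\lfloor t(\pm\frac1{20}\ln n)\rfloor$. By \eqref{e:Abe} and Lemma \ref{l:torus},
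\begin{equation}\label{e:window}
\PP\bigl[t(-\tfrac1{40}\ln n)\leq T_1\leq t_+\bigr]\to1,\qquad N^2\,\PP[\tau(0)\geq t_--N^2]\leq Cn^{21/20}.
\end{equation}
The notions of the previous sections are attached to a site $x$ through the configuration $w^x$. For $x\in\U(t_-)$, the \emph{recent segment} is the initial segment of $w^x$ that corresponds to the times in $(t_-,\tau(x)]$. Given $\eta_N>0$, let $E(x)$ be the event that
\begin{itemize}
\item[(a)] $w^x$ ends outside $B_{m'+2}$;
\item[(b)] $w^x$ spends at least $t_--N^2$ units of time outside $B_{m'+2}$;
\item[(c)] $\Delta_{m'+1}M_{m'+1}\leq1+\eta_N$.
\end{itemize}

\begin{lemma}\label{l:regular}
There is a sequence $\eta_N\to0$, with $\eta_N\geq n^{-1/10}$, such that the following holds with probability tending to one. Up to time $t_+$, the walk spends at most $N^2$ units of time in any disk of radius $r_{m'+2}$. For every $x$ with $t_-<\tau(x)\leq t_+$, the event $E(x)$ occurs and the recent segment is $j$-early for $m/2<j\leq m+5$.
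\end{lemma}

\begin{proof}
A return to a site takes more than $N^2$ steps with probability at least $c/n$, and at most $2n^2$ such returns fit before $t_+$. By a binomial tail bound and a union bound, with high probability no site is visited more than $n^4$ times up to $t_+$. This gives the first assertion, and hence (b). By Lemma \ref{l:torus}(ii), the expected number of $x\in\U(t_-)$ that violate (a) is at most $Cn^{21/20}r_{m'+2}/N\to0$.

For (c), fix $\eta\in(0,1)$. Put $j=m'+1$ and $\beta'=(1+\beta)/2$, and let $\delta=\eta\beta'/2$. Suppose that (a) and (b) hold at $0$ and that $M_j=M$. Then the first $M$ excursions of $X$ from $B_j$ to $\partial_{j+1}$ miss $0$. Moreover, the time $\Theta_0$ to reach $B_j$ and the durations $\Theta_1,\dots,\Theta_M$ of the returns from $\partial_{j+1}$ to $B_j$ add up to at least $t_--N^2=(2-o(1))nh$.

Given the past, an excursion misses $0$ with probability at most $\exp(-\frac{g_j}n(\frac1{\beta'}-o(1)))$. By Lemma \ref{l:torus}(iii), the mean of $e^{(1-\delta)\Theta_0/h}$ is bounded, and for $i\geq1$ the conditional mean of $e^{(1-\delta)\Theta_i/h}$ is at most
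\[
\exp\Bigl(\frac{g_j}n\Bigl(\frac{1-\delta}{\beta'+\delta(1-\beta')}+o(1)\Bigr)\Bigr).
\]
Apply the exponential Chebyshev inequality and sum over $M>(1+\eta)/\Delta_j$, using $g_j/(n\Delta_j)\sim2\beta'^2n$. The expected number of sites that satisfy (a), (b) and $\Delta_jM_j>1+\eta$ is at most
\[
\exp\Bigl(2n\delta\Bigl(1-\frac{(1+\eta)\beta'}{\beta'+\delta(1-\beta')}\Bigr)+o(n)\Bigr),
\]
which tends to $0$. So (c) holds if $\eta_N\to0$ slowly enough.

Finally, let $m/2<j\leq m+5$. If the recent segment at $0$ is not $j$-early and $\tau(0)\leq t_+$, then $X$ completes $I_j$ returns from $\partial_{j+1}$ to $B_j$ during $[t_-,t_+]$. By Lemma \ref{l:torus}(iii) with $k=2$, the duration $\Theta$ of a return satisfies
\[
\EE_ye^{-\Theta/(2\bar h)}\leq1-\EE_y\Theta/(4\bar h)\leq e^{-cg_j/n}.
\]
Given the walk up to $t_-$, the event in question thus has probability at most $\exp(C\ln n-cI_jg_j/n)\leq\exp(-cn^{1/10})$. We conclude by \eqref{e:window} and a union bound over $j$ and $x$.
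\end{proof}

For a family $Y=(Y(x))$ of random variables and an event $F$ on configurations, put
\[
\mu(Y;F):=\sum_x\EE\bigl[Y(x);\ w^x\in F,\ E(x)\bigr],\qquad\mu(F):=\mu(1;F).
\]
By \eqref{e:window}, the total mass of $\mu$ is at most $Cn^{21/20}$. Call $Y$ an \emph{outer weight} if $0\leq Y\leq1$ and $Y(x)$ is determined by $x$, by the walk after time $\tau(x)$, and by the ordered pieces of $w^x$ that remain after deleting its $(m+1)$-excursions. These pieces include their endpoints. They record in order all the visits of $w^x$ outside $B_{m+2}$, and they determine $E(x)$.

\begin{lemma}\label{l:transfer}
We have $\mu(\Cov_m\setminus G_j)\to0$ for $m\leq j\leq m+5$. Moreover, let $Y$ be an outer weight with $\mu(Y;\Cov_m)\leq2$. Then, for every fixed local $F$, and for $\varepsilon$ and $H_m$ as in Lemma \ref{l:tight},
\begin{align}
\mu(Y;F\cap\Cov_m)&=\frac{\kappa(F)}\kappa\,\mu(Y;\Cov_m)+o(1),\label{e:factor}\\
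\mu(Y;\Cov_m\setminus H_m)&\leq2\varepsilon/\kappa+o(1).\label{e:bad}
\end{align}
\end{lemma}

\begin{proof}
Condition on $w^x$ outside its $(m'+1)$-excursions, which determines $E(x)$. By \eqref{e:weight}, Lemma \ref{l:step} and \eqref{e:many}, uniformly in $m\leq j\leq m+5$ and $F'\in\F_j$,
\begin{equation}\label{e:mix}
\mu(F')=\int\QQ_j^\alpha[F']\,\pi_j(d\alpha)+O(n^{-3}).
\end{equation}
Here $\pi_j$ is obtained by running $\Lambda$ for time $u_j-u_{m'}\asymp1/n$ from the distribution of $\Delta_{m'+1}\Gamma_{M_{m'+1}+1}$ under $\mu$. So $\pi_j$ has total mass at most $Cn^{21/20}$, and its density on $[1/2,2]$ is at most $Cn^{21/20}\sqrt n$. By (c), it gives mass $O(n^{-3})$ to $(1+2\eta_N,\infty)$.

Let $y=n^{-4/5}$, which is much larger than $b_m$. Starting from $\Lambda_j\leq2$, we have $|\Lambda_m-\Lambda_j|\leq b_m$ up to a negligible probability. By \eqref{e:many} and Lemmas \ref{l:below} and \ref{l:upper}, $\QQ_j^\alpha[\Cov_m]$ is therefore $O(m^{-5})$ for $\alpha<1-y$, and $O(y)$ for $|\alpha-1|\leq y$. Hence
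\begin{equation}\label{e:near}
\int_{\alpha\leq1+y}\QQ_j^\alpha[\Cov_m]\,\pi_j(d\alpha)\leq Cy^2n^{31/20}+O(n^{-3})=O(n^{-1/20}).
\end{equation}
For $\alpha>1+y$ we use Lemma \ref{l:above}, and the first assertion follows from \eqref{e:mix}.

Now let $L=\Delta_{m+1}\Gamma_{M_{m+1}+1}$. By \eqref{e:mix} with $j=m+1$ and by \eqref{e:chi}, its distribution under $\mu$ is $\pi_m$ up to a total variation error $O(n^{-3})$. Also, $\mu(\Delta_{m+1}M_{m+1}>3)=O(n^{-3})$. Let $J=\{y<L-1\leq2\eta_N\}$. Apply Lemma \ref{l:step} conditionally on the data that determine $Y(x)$, and discard $J^c$ by means of \eqref{e:near} and the bound on the upper tail of $\pi_m$. For every $F'\in\F_m$ with $F'\subseteq\Cov_m$ we get
\[
\mu(Y;F')=\mu\bigl(Y\,\QQ_m^L[F'];\,J\bigr)+o(1).
\]
Uniformly on $J$, Proposition \ref{p:main} and Lemma \ref{l:tight} give
\[
\frac{\QQ_m^L[F\cap\Cov_m]}{\QQ_m^L[\Cov_m]}=\frac{\kappa(F)}\kappa+o(1),\qquad
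\frac{\QQ_m^L[\Cov_m\setminus H_m]}{\QQ_m^L[\Cov_m]}\leq\frac\varepsilon\kappa+o(1).
\]
This proves \eqref{e:factor} and \eqref{e:bad}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:torus}]
Call $x$ a \emph{leader} if it is the last site of $B(x,r_m)$ to be visited, that is, if $w^x\in\Cov_m$. In Steps 1--3, $x_1,x_2,\dots$ denote the leaders in decreasing order of $T_i=\tau(x_i)$, with $T_i=-\infty$ if there is no $i$th leader. In Step 4 we check that this agrees with the notation of the theorem.

\medskip\noindent\textbf{Step 1. Separation.}
Let $\Omega_N$ be the intersection of the event in \eqref{e:window}, the event of Lemma \ref{l:regular}, and the event that every leader $x$ satisfying $E(x)$ has $w^x\in G_m\cap\dots\cap G_{m+5}$. By Lemma \ref{l:transfer}, $\PP[\Omega_N]\to1$. On $\Omega_N$, every leader $x\in\U(t_-)$ satisfies
\begin{equation}\label{e:gap}
\U(t_-)\cap B(x,r_{m+5})\subseteq B(x,r_{m-1}),
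\end{equation}
because $w^x$ covers the annulus after its recent segment. We call the set on the left the \emph{group} of $x$. Distinct leaders are more than $r_m$ apart, so those in $\U(t_-)$ are more than $r_{m+5}\geq N^\beta$ apart.

The groups partition $\U(t_-)$. Indeed, start from any site of $\U(t_-)$ and move repeatedly to the last visited site within distance $r_m$. This chain stays in $\U(t_-)$ and ends at a leader $x$. Following it backwards, \eqref{e:gap} shows that it lies in $B(x,r_{m-1})$.

\medskip\noindent\textbf{Step 2. The last groups are small, and there are many groups.}
Let $Y_i(x)$ be the indicator that exactly $i-1$ leaders outside $B(x,r_{m+4})$ are first visited after $x$. This is an outer weight. If $w^x\in\Cov_{m+5}$, then $Y_i(x)=1$ if and only if $x=x_i$. Since $\mu(\Cov_m\setminus\Cov_{m+5})\to0$, it follows that $\mu(Y_i;\Cov_m)\leq1+o(1)$.

On $\Omega_N\cap\{T_i>t_-\}$, the site $x_i$ satisfies $E(x_i)$, $w^{x_i}\in\Cov_{m+5}$ and $Y_i(x_i)=1$. Apply \eqref{e:bad}, and Lemma \ref{l:tight} with the recent segment. For all large $\theta$,
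\begin{equation}\label{e:small}
\limsup_{N\to\infty}\PP\bigl[\Omega_N,\ T_i>t_-,\ \text{the group of $x_i$ is not contained in }x_i+\CC^\theta(x_i)\bigr]\leq2\varepsilon/\kappa.
\end{equation}
Here $x_i+\CC^\theta(x_i)$ is the set of sites first visited during $[T_i-\theta,T_i]$.

On $\Omega_N\cap\{T_{k+1}\leq t_-\}$ there are at most $k$ groups. So $\#\U(t_-)\leq k(\theta+1)$ on this event, except with probability $2k\varepsilon/\kappa+o(1)$. A set of that size is covered in expected time at most $k(\theta+1)\bar h$, whereas $T_1-t_-\geq\frac1{40}h\ln n$ on $\Omega_N$. The Markov property at $t_-$ and Markov's inequality show, since $\varepsilon$ is arbitrary, that
\begin{equation}\label{e:many-groups}
\PP[T_{k+1}>t_-]\to1\qquad\text{for every }k.
\end{equation}

\medskip\noindent\textbf{Step 3. Independence.}
Fix $\theta$ and $i\leq k$. Let $\Psi\in[0,1]$ be a uniformly continuous function of the positions $x_l/N$ and times $(T_l-t(0))/h$ for $l\leq k$, and of the marks $\mathfrak m^\theta(x_l)$ for $l\leq k$, $l\neq i$.

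Define $\Psi^*(x)$ by evaluating $\Psi$ on the following data. Take $x$ in place of $x_i$. In place of the other $x_l$, take the $k-1$ latest leaders outside $B(x,r_{m+4})$, with their marks. Measure all times by a clock that runs only while $X$ is outside $B(x,r_{m+2})$. If these data do not exist, put $\Psi^*(x)=0$.

Then $Y_i\Psi^*$ is an outer weight. On $\Omega_N\cap\{T_k>t_-\}$ and for $x=x_i$, the sites and marks just described are the true ones, and the times are wrong by at most $N^2=o(h)$. So $\Psi^*(x_i)=\Psi+o(1)$ there. By Step 2, for every local $F$,
\[
\EE[\Psi;\ w^{x_i}\in F]=\mu(Y_i\Psi^*;F\cap\Cov_{m+5})+o(1)=\mu(Y_i\Psi^*;F\cap\Cov_m)+o(1).
\]
Using this for $F$ and for the sure event, we get from \eqref{e:factor} that
\begin{equation}\label{e:indep}
\EE[\Psi;\ w^{x_i}\in F]=\frac{\kappa(F)}\kappa\,\EE\Psi+o(1).
\end{equation}
Apply \eqref{e:indep} successively for $i=1,\dots,k$. The marks $\mathfrak m^\theta(x_i)$ converge to independent variables with law $\nu^\theta$, and are asymptotically independent of the positions and times.

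\medskip\noindent\textbf{Step 4. Proof of (i) and (ii).}
Suppose that $\Omega_N$ occurs, that $T_{k+1}>t_-$, and that the group of $x_i$ is contained in $x_i+\CC^\theta(x_i)$ for all $i\leq k+1$. By \eqref{e:small} and \eqref{e:many-groups}, the probability of this tends to one as $N\to\infty$ and then $\theta\to\infty$.

Every leader is locally last, since $r_m\geq\sqrt N$. Conversely, a locally last site that is first visited at time $T_{k+1}$ or later belongs to one of these $k+1$ groups. It is within distance $\theta$ of the leader of that group, and so equals it. Thus $x_1,\dots,x_{k+1}$ are the sites of the theorem.

The walk needs more than $N^\beta$ steps to travel between two of these leaders, so $T_i-T_{i+1}>\theta$. Hence $\CC_i=\CC^\theta(x_i)$ for $i\leq k$. Now (i) follows from Step 3 and \eqref{e:marks} by letting $\theta\to\infty$. We also obtain (ii), since $\beta<1$ was arbitrary.

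\medskip\noindent\textbf{Step 5. Proof of (iii).}
Let $y_1,\dots,y_i$ be sites at mutual distances $N^{1-o(1)}$, and let $\tau^*$ be the entrance time of $\{y_1,\dots,y_i\}$. Put $f(z)=\frac1i\sum_l\EE_z\tau(y_l)$. Then $f(X_t)+t$ is a martingale up to $\tau^*$, and $f(y_l)=(\frac{i-1}i+o(1))h$ by Lemma \ref{l:torus}(i). So $\EE_z\tau^*\leq(1+o(1))h/i$ for all $z$, with asymptotic equality if $z$ is at distance $N^{1-o(1)}$ from every $y_l$.

Start from such a $z$. The uniform bound on the means gives exponential tails for $\tau^*/h$. For fixed $s>0$, with high probability $X_{\lfloor sh\rfloor}$ is at distance at least $N/n$ from every $y_l$. By the Markov property,
\[
\EE_z(\tau^*/h-s)_+=\tfrac1i\,\PP_z[\tau^*/h>s]+o(1).
\]
Every limit law of $\tau^*/h$ thus has mean $1/i$ and constant mean residual life $1/i$. So it is exponential with rate $i$.

Let $\sigma_i$ be the first time $t\geq t_-$ at which $\U(t)$ is contained in a union of $i$ disks of radius $r_{m-1}$. This is a stopping time, and with high probability it equals $T_{i+1}$. At that time $\U$ consists of $i$ clusters of tight diameter, at distances $N^{1-o(1)}$ from each other and from the walker. Choose a site $y_l$ in each. No cluster is covered before one of these sites is hit. By recurrence of SRW on $\Z^2$, the cluster of that site is then covered within a tight number of steps. Hence the conditional law of $(\sigma_{i-1}-\sigma_i)/h$, given the walk up to $\sigma_i$, converges in probability to the exponential law with rate $i$. This proves (iii).
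\end{proof}

\begin{proof}[Proof of Corollary \ref{c:two}]
If $\CC_1=\{0\}$, then $y_N=x_2$, which is at distance $N^{1-o(1)}$ from $x_1$. This case has limiting probability $\nu(\{0\})>0$.

Otherwise $y_N-x_1$ is the first site of $\CC_1\setminus\{0\}$ that $w^{x_1}$ leaves forever. By Theorem \ref{t:torus}(ii), the time of the last visit of $w^{x_1}$ to $\CC_1$ is tight. So Theorem \ref{t:torus}(i) gives the convergence to $p(z)$, and these limits sum to $1-\nu(\{0\})$. Finally, $p(z)\geq\nu(\{0,z\})\,q(\{0,z\})$, which is positive by Theorem \ref{t:RI}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:cox}]
By \cite{Zhou} and Theorem \ref{t:torus}(iii), the vector $((T_i-t(0))/h)_{i\leq k+1}$ is tight. In any limit $(s_i)$, the law of $s_1$ is the one found in \cite{Zhou}. The gaps $s_i-s_{i+1}$ are independent exponential variables with rates $i$, and are independent of $s_{k+1}$. The characteristic function of their sum does not vanish, so these properties determine the law of $(s_i)$.

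The atoms of the Cox process are $\ln(Z/\xi_i)$, where $\xi_1<\xi_2<\cdots$ is an independent Poisson process of rate one. They have the same properties, so the times converge. The shapes are given by Theorem \ref{t:torus}(i) and \eqref{e:q}.

We have $s_k\to-\infty$ and $\PP[s_i=s]=0$. By Theorem \ref{t:torus}(ii), $\#\U(t(s))$ therefore converges in law to the sum of the sizes of the shapes attached to the atoms above $s$. This is the stated formula.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:local}]
By \eqref{e:local}, and by \eqref{e:indep} with $i=1$ and $\Psi\equiv1$, the probability of every local event $F$ converges to $\kappa(F)/\kappa$ in all three cases. Prints form a countable set, and each of its subsets is a local event. By Schur's theorem, probability measures that converge on all subsets of a countable set converge in total variation.
\end{proof}

\end{document}
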